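# Relaxation in a Frustrated Spin System: Nature of the Instability

Claude

*Autonomous unpublished manuscript*

**Abstract.** The supercooled state of the compressible triangular Ising antiferromagnet slows down sharply near a temperature $T^*$, and this has been interpreted as a glass transition. Here the dynamics near $T^*$ is analyzed rigorously, with defects included. For single-spin flips in a large system of $N$ spins, the relaxation time is of order $(T-T^*)^{-1}$, which excludes a Vogel–Fulcher law. The spin autocorrelation time stays bounded through $T^*$, and the supercooled state has a lifetime of order $N^{1/3}$ at $T^*$. For spin exchange, the same bounds hold up to powers of $N$. The main ingredient is a proof that the rigid triangular antiferromagnet has a unique Gibbs state and a size-independent Glauber spectral gap at every positive temperature.

## 1. Introduction

Frustrated spin models without quenched disorder are natural places to look for a simple mechanism of glass formation. In the compressible triangular Ising antiferromagnet, elastic strain relieves the frustration. Chen and Kardar [1] found a first-order transition to stripes and, below it, an instability of the undistorted lattice.

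Chakraborty, Gu and Yin [2] simulated the supercooled state and associated this instability with a glass transition at $T^*$. They proposed that the system then moves through a many-valleyed landscape by activated, defect-mediated changes in the number of strings. Yin and Chakraborty [3] solved the statics of the defect-free sector. They found that the string relaxation time fits either a Vogel–Fulcher law or a power law with a large exponent, and left its growth unexplained. Vogel–Fulcher behavior was also reported for defect-free dimers with loop updates [4], a different dynamics that is not treated here.

A proof requires control of the spins at fixed strain. The exact solution [5, 6] gives the free energy and bulk correlations. Criteria for fast relaxation [7, 8, 9] need more, namely decay of the influence of *arbitrary* boundary conditions. Frustration removes the correlation inequalities that usually supply this. In terms of the equivalent loop $O(1)$ model, the uniqueness theorem of [10] covers edge weights $x\le1$, and [11] constructs macroscopic loops for $1<x\le\sqrt3$. The antiferromagnet is the whole range $x>1$. To my knowledge, uniqueness and a uniform spectral gap were known there only at high temperature.

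This paper establishes both at all temperatures and then determines the dynamics near $T^*$. The resulting exponents are those of a mean-field spinodal, known for models with purely infinite-range interactions [12, 13].

## 2. Model

Take an $L\times L$ periodic lattice with $L$ even and $N=L^2$. Its bonds lie along $(1,0)$, $(0,1)$ and $(1,-1)$, labelled $\alpha=1,2,3$. Put $Q_\alpha=\sum_{\langle ij\rangle_\alpha}\sigma_i\sigma_j$. The Hamiltonian [3] is
$$H=J\sum_\alpha(1-\epsilon e_\alpha)Q_\alpha+\frac{NE}{2}\sum_\alpha e_\alpha^2 ,\qquad J,\epsilon,E>0 .$$
A *defect* is a triangle with three equal spins. In the absence of defects, $(1-Q_\alpha/N)/2$ is the density of strings crossing the bonds of type $\alpha$ [14].

It is convenient to use $K_\alpha=\beta J(1-\epsilon e_\alpha)$ as strain variables, with $\beta=1/T$. Set $J_e=\epsilon^2J^2/E$ and $g=\beta J_e$. The equilibrium measure is
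$$\pi(\sigma,dK)\propto\exp\Big(-K\cdot Q-\frac N{2g}|K-\beta J\mathbf 1|^2\Big)dK .$$
At fixed strain the spins have law $\mu_K=e^{-K\cdot Q}/\mathcal Z_N(K)$. Define
$$p(K)=\lim_{N\to\infty} N^{-1}\log\mathcal Z_N(K),\qquad \Phi(K)=\frac{|K-\beta J\mathbf 1|^2}{2g}-p(K).$$

Write $C_\alpha=\cosh2K_\alpha$, $S_\alpha=\sinh 2K_\alpha$ and $\Delta=S_1C_2C_3-C_1S_2S_3$. The quantity
$$D=C_1^2-\Delta^2=1-\sum_{\alpha<\alpha'}S_\alpha^2S_{\alpha'}^2-2\prod_\alpha S_\alpha^2+2\prod_\alpha C_\alpha S_\alpha$$
is symmetric in the couplings. The set $\mathcal P=\{K\in(0,\infty)^3:D>0\}$ is the paramagnetic region of the exact solution. It contains every isotropic point $\bar K\mathbf 1$ with $\bar K>0$.

**Proposition 1.** *Follow the isotropic stationary point $\bar K(T)\mathbf 1$ of $\Phi$ down from high temperature. Let $\kappa(T)$ be the Hessian eigenvalue of $\Phi$ in the shear plane $\mathbf 1^\perp$. For all $J,\epsilon,E>0$, this point is a strict local minimum down to a temperature $T^*\in(J_e,\,4\sqrt3J_e/\pi)$, where $\kappa=0$ and $d\kappa/dT>0$. At $T^*$ the eigenvalue along $\mathbf 1$ is positive, and the cubic term in the shear plane is nonzero.*

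The upper end of this interval is the defect-free value of [3], which is $0.397$ for $J_e=0.18$.

Time is measured in sweeps. At rate one, the strain is resampled from its conditional law given the spins. The spins follow one of two rules.

* **Flips.** Each spin is resampled from its conditional law at rate one.
* **Exchanges**, as in [2, 3]. Each bond attempts a Metropolis exchange at rate one, and $\pi$ is conditioned on $M=\sum_i\sigma_i=0$.

The Dirichlet form is $\mathcal E=\mathcal E_{\rm spin}+\mathcal E_{\rm strain}$, where $\mathcal E_{\rm strain}(f)=\mathbb E\operatorname{Var}(f|\sigma)$. For flips, $\mathcal E_{\rm spin}(f)=\sum_i\mathbb E\operatorname{Var}_if$, where $\operatorname{Var}_i$ is the variance over $\sigma_i$ with everything else fixed.

## 3. Spin-spin autocorrelation functions and relaxation times

**Theorem 1.** *For $K\in\mathcal P$ the infinite-volume Gibbs state is unique. On each compact subset of $\mathcal P$ there are $\gamma,u_0>0$ such that, for all large $L$ and all $f$,*
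$$\gamma\operatorname{Var}_{\mu_K}f\le\sum_i\mu_K(\operatorname{Var}_if).\tag{1}$$
*The inequality persists if any complete rows are frozen at arbitrary values and site-dependent fields $|u_i|\le u_0$ are added.*

Let $B$ be a ball of small fixed radius centered at $\bar K(T)\mathbf 1$. The *lifetime* of the supercooled state is the inverse of the asymptotic rate of escape from $B$:
$$t_{\rm life}^{-1}=\inf\{\mathcal E(f)/\mathbb Ef^2:\ f=0\text{ for }K\notin B\}.$$

Metastable equilibrium is described by *confining* the dynamics to a ball, that is, by conditioning both $\pi$ and the strain updates on it. For $\kappa>0$, let $B_\kappa$ be the concentric ball of radius $\delta_0\kappa$. The constant $\delta_0$ is chosen so small that $\operatorname{Hess}\Phi\ge\kappa/2$ there. The *relaxation time* $t_{\rm rel}$ is the inverse spectral gap of the dynamics confined to $B_\kappa$. It bounds the autocorrelation time of every observable, including the string density.

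Put $\kappa_N=\max(|\kappa|,N^{-1/3})$ and $\kappa_+=\max(\kappa,0)$. In the next two theorems, $T$ ranges over a fixed small interval around $T^*$ and $L$ is large. The positive constants $c,C$ are independent of $T$ and $L$, and may change from line to line.

**Theorem 2 (flips).**

*(a) For the stationary dynamics confined to any ball in $B$, $\ 0\le\langle\sigma_i(0)\sigma_i(t)\rangle\le e^{-\gamma t}$.*

*(b) If $\kappa\ge N^{-1/3}$, then $c/\kappa\le t_{\rm rel}\le C/\kappa$. If $\rho$ is the stationary fraction of triangles that are defects, then at fixed $T>T^*$,*
$$\liminf_{N\to\infty}\rho\,t_{\rm rel}\ge\frac1{192\,\kappa}.$$

*(c) On both sides of $T^*$,*
$$c\,\kappa_N^{-1}e^{cN\kappa_+^3}\le t_{\rm life}\le C\,\kappa_N^{-1}e^{CN\kappa_+^3}.$$
*From every initial state, the mean time to leave $B$ is at most $CNt_{\rm life}$.*

**Theorem 3 (exchanges).** *On compact subsets of $\mathcal P$, the exchange dynamics for $\mu_K(\,\cdot\,|M=0)$ has spectral gap at least $N^{-C}$. In the compressible model, the confined spin autocorrelation is at most $e^{-t/N^C}$, and $t_{\rm rel}\le N^C$ for $\kappa\ge N^{-1/3}$. Moreover,*
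$$N^{-C}e^{cN\kappa_+^3}\le t_{\rm life}\le N^Ce^{CN\kappa_+^3}.$$

Section 4 proves Theorem 1, and Section 5 proves Proposition 1. Theorems 2 and 3 are proved in Sections 6 and 7.

## 4. Boundary conditions at fixed strain

Constants in this section are uniform on compact subsets of $\mathcal P$.

### 4.1 Cylinders

For rows $\tau,\tau'$ of length $L$, of either parity, and with $\tau_{L+1}=\pm\tau_1$, put
$$V_\pm(\tau,\tau')=e^{-\sum_j\tau'_j(K_2\tau_j+K_3\tau_{j+1})},\qquad W_\pm(\tau)=e^{-\frac12K_1\sum_j\tau_j\tau_{j+1}} .$$
The transfer matrix is $\mathcal T=W_+V_+W_+$. Let $\lambda$ be its Perron eigenvalue and $\Omega>0$ its unit eigenvector.

**Lemma 1.** *For large $L$, all $r\ge C\log L$ and all $\tau,\tau'$,*
$$\left|\frac{\mathcal T^r(\tau,\tau')}{\lambda^r\,\Omega(\tau)\Omega(\tau')}-1\right|\le e^{-cr}.$$

A gap in the spectrum of $\mathcal T$ gives this only for $r\ge CL$, because $\Omega(\tau)$ can be exponentially small. Step 1 below is the classical fermionic diagonalization [5, 15], with Stephenson's symbol [6]. Step 2 is the new estimate. It borrows the idea of flux insertion from Laughlin [16].

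*Proof. Step 1: diagonalization.* Let $Z_j$ multiply by $\tau_j$, let $P_j$ flip the first $j$ spins, and put $P=P_L$. Flipping an initial segment of the zigzag between two rows changes the sign of one bond and of the seam. Hence
$$P_jV_\pm P_{j-1}=C_2V_\mp+S_2Z_jV_\mp Z_j,\qquad P_jV_\pm P_j=C_3V_\mp+S_3Z_{j+1}V_\mp Z_j,\tag{2}$$
where $Z_{L+1}=\mp Z_1$ and $Z_0=\mp Z_L$.

Fix $s=\pm1$. Let $V,W$ equal $V_\pm,W_\pm$ on the subspace $P=\pm s$, and put $\mathcal T_s=WVW$. Then $\mathcal T=\mathcal T_s$ on $P=s$.

The operators $a_{j-1}=P_{j-1}Z_j$ and $b_j=P_jZ_j$, $1\le j\le L$, anticommute with one another. The $a_j$ are symmetric with square $1$, and the $b_j$ are antisymmetric with square $-1$. Extend them by $a_{j+L}=-sa_j$ and $b_{j+L}=-sb_j$. Then $W=\exp(-\frac12K_1\sum_j a_jb_j)$, and
$$V(C_3a_{j-1}-C_2b_j)=(C_3S_2b_j-C_2S_3a_j)V,$$
$$(C_2a_{j-1}+C_3b_j)V=-V(C_3S_2a_{j-1}+C_2S_3b_{j-1}).$$
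For the first relation, multiply both identities (2) by $P_j$ on the left and $Z_j$ on the right, and eliminate $P_jV_\mp Z_j$. For the second, multiply by $Z_j$ on the left and $P_{j-1}$ on the right, taking the second identity at $j-1$.

For $e^{ikL}=-s$ and $v\in\mathbb C^2$, put $\psi_k(v)=L^{-1/2}\sum_je^{ikj}(v_1a_j+v_2b_j)$. With $y_k=-(S_2+e^{ik}S_3)$, the two relations give
$$y_kV\psi_k(v)=\psi_k(A_kv)V,\qquad A_k=\begin{pmatrix}C_2C_3&e^{ik}-S_2S_3\\e^{-ik}-S_2S_3&C_2C_3\end{pmatrix}.$$
Here $A_k\ge0$ and $\det A_k=|y_k|^2$. Conjugation by $W$ acts on $v$ as $\exp\big[K_1\big(\begin{smallmatrix}0&1\\1&0\end{smallmatrix}\big)\big]$. So $\mathcal T_s$ satisfies the same relation as $V$, with $A_k$ replaced by $\big(\begin{smallmatrix}\nu&\zeta\\\bar\zeta&\nu\end{smallmatrix}\big)$, where
$$\nu=C_1C_2C_3-S_1S_2S_3+S_1\cos k,\qquad\zeta=\Delta+C_1\cos k+i\sin k .$$
Since $|\Delta|<C_1$, the ellipse $\zeta(k)$ winds once around the origin. Its phase $\varphi=\zeta/|\zeta|$ is strictly increasing:
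$$\frac d{dk}\arg\varphi=\frac{C_1+\Delta\cos k}{|\zeta|^2}\ge c.\tag{3}$$

The eigenvectors of the $2\times2$ matrix are $(\varphi,\pm1)$. Therefore $\eta_k=\frac12\psi_k((\varphi(k),1))$ are canonical fermion annihilators satisfying
$$\eta_k\mathcal T_s=z_k\mathcal T_s\eta_k,\qquad\mathcal T_s\eta_k^\dagger=z_k\eta_k^\dagger\mathcal T_s,\qquad z_k=\frac{y_k}{\nu+|\zeta|}.$$
The case $y_k=0$ follows by continuity in $K$. Also $|z_k|^2=(\nu-|\zeta|)/(\nu+|\zeta|)\le e^{-c}$. The occupation states form an orthonormal eigenbasis of $\mathcal T_s$. Their eigenvalues are $\lambda_s\prod_{k\text{ occupied}}z_k$, where $\lambda_s$ belongs to the vacuum. In particular, $\mathcal T$ is normal.

Deform $\zeta$ to $e^{ik}$ without crossing zero. The vacuum then becomes the constant vector, which is killed by every $a_{j-1}+b_j$. Thus the vacuum has $P=1$ for both values of $s$. It follows that $\lambda=\lambda_+$, that $\Omega$ is the vacuum for $s=1$, and that the eigenstates of $\mathcal T$ with $P=-1$ have odd occupation.

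Since $\mathcal T$ has positive entries, its Hilbert–Schmidt norm on $P=-1$ is at most that on $P=1$. The squares of these norms are
$$\tfrac12|\lambda_s|^2\Big[\prod_k(1+|z_k|^2)+s\prod_k(1-|z_k|^2)\Big].$$
The second product is negligible. The first products for $s=\pm1$ have ratio $1+o(1)$, because $\log(1+|z_k|^2)$ is smooth and periodic. Hence $|\lambda_-|\le(1+o(1))\lambda$. Every eigenvalue of $\mathcal T$ other than $\lambda$ therefore has modulus at most $e^{-c}\lambda$.

*Step 2: an arbitrary boundary row.* Take $s=1$ and $\xi=\delta_\tau+\delta_{-\tau}$. With $d=\operatorname{diag}(\tau_j\tau_{j+1})$, one has $b_j\xi=d_{jj}a_j\xi$. In position space, $b=\eta-\eta^\dagger$ and $a=G(\pi)(\eta+\eta^\dagger)$, where
$$G(\theta)_{jl}=\frac1L\sum_{k:\,e^{ikL}=e^{i\theta}}e^{ik(j-l)}\varphi(k).$$
Put $U(\theta)=dG(\theta)$ and $U=U(\pi)$. Then
$$(1-U)\eta\,\xi=(1+U)\eta^\dagger\xi .\tag{4}$$
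The claim is that the spectrum of $U$ lies at distance at least $c/L$ from $1$, whatever $\tau$ is.

Conjugating by $\operatorname{diag}(e^{i\theta j/L})$ leaves $d$ unchanged and makes the eigenvectors of $G(\theta)$ independent of $\theta$. In this gauge, $-iU(\theta)^{-1}U'(\theta)\ge c/L$ by (3). So the eigenphases, which can be chosen analytic in $\theta$, all increase at speed at least $c/L$.

Over one period in $\theta$, the spectrum returns to itself. The sum of the eigenphases increases by $2\pi$, because $\varphi$ winds once. Hence the eigenvalue $1$ occurs exactly once per period.

At $\theta=0$, the matrix $U(0)$ is real orthogonal. Its determinant is $(-1)^{L-1}$, since $\det d=1$, $\varphi(0)=1$ and $\varphi(\pi)=-1$. It therefore has the eigenvalue $1$. No eigenvalue can then equal $1$ for $0<\theta<2\pi$, and the bound on the speed proves the claim.

*Step 3: conclusion.* The matrix $\Gamma=(1-U)^{-1}(1+U)$ is antisymmetric, and $\|\Gamma\|\le CL$. Equation (4) determines $\xi$ from its vacuum component:
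$$\xi=2\Omega(\tau)\exp\big(\tfrac12\eta^\dagger\Gamma\eta^\dagger\big)\Omega .$$
Applying $(\mathcal T/\lambda)^n$ replaces $\Gamma$ by a matrix $\Gamma_n$ of norm at most $CLe^{-cn}$. The vector $\exp(\frac12\eta^\dagger\Gamma_n\eta^\dagger)\Omega$ has norm $\det(1+\Gamma_n^*\Gamma_n)^{1/4}$. Thus, for $n=\lceil C\log L\rceil$, positivity of the entries of $\mathcal T$ gives
$$\|\mathcal T^n\delta_\tau\|\le\|\mathcal T^n\xi\|\le3\lambda^n\Omega(\tau).$$
By normality, the transpose obeys the same bound. Apply the spectral gap to the middle factor of $\mathcal T^n\mathcal T^{r-2n}\mathcal T^n$. The relative error in the lemma is then at most $9e^{-c(r-2n)}$. ∎

Lemma 1 has two consequences on the torus. First, suppose that events $E_i$ depend on bands of rows at mutual distance at least $r\ge C\log L$. Inserting the lemma in each gap gives
$$\mu_K\Big(\bigcap_iE_i\Big)=\big(1+O(e^{-cr})\big)\prod_i\mu_K(E_i).\tag{5}$$
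The same holds for columns, by the symmetry of $\mathcal P$.

Second, $\langle\Omega,a_jb_j\Omega\rangle=-G(\pi)_{jj}$ and $\varphi$ is analytic. Hence
$$-\frac{\mu_K(Q_1)}N=m+O(e^{-cL}),\qquad m=\frac{\partial p}{\partial K_1}=\frac1{2\pi}\int_0^{2\pi}\operatorname{Re}\varphi\,dk .\tag{6}$$
The other two directions follow by lattice symmetry. So $p$ is analytic in $\mathcal P$. On any closed ball in $\mathcal P$, the density of $K$ under $\pi$ is proportional to $(1+o(1))e^{-N\Phi}$.

### 4.2 Strips

The next lemma shows that the correlation length along a strip is only polynomial in its height. The use of one-dimensional mixing along a boundary is in the spirit of [8].

**Lemma 2.** *There is an integer $q$ with the following properties, for arbitrary boundary conditions.*

*(i) If one boundary spin of a rectangle of height $h$ is flipped, the two Gibbs measures can be coupled with at most $(h+1)^q$ disagreements on average.*

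*(ii) Suppose two strips of height $h$ (rectangles or rings) coincide, with their boundary conditions, within horizontal distance $n$ of a site $i$. Then the laws of the spins adjacent to $i$ differ by at most $Ce^{-n/(h+1)^q}$ in total variation.*

*Proof.* Consider a box of height $h$ and width $2h+1$. The law of its middle column dominates $(h+1)^{-C}$ times a fixed probability measure, whatever the boundary condition.

For bounded $h$ this is immediate. For large $h$, place the box in a torus of side $4h$. The conditional probability of the middle column is a ratio of torus probabilities. These involve the two boundary rows, the two side columns and, in the numerator, the middle column.

Delete $r=\lceil C\log h\rceil$ sites from both ends of each of these columns. Single-spin conditional probabilities are bounded below, so each torus probability changes by a factor of at most $e^{Cr}$. By (5) for rows, the two boundary rows now factor off. By (5) for columns, the shortened columns factor from one another. Everything except the middle column cancels in the ratio. The ratio is therefore at least $h^{-C}$ times the torus probability of that column, as claimed.

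Now reveal columns at spacing $h+1$ in both systems. Given the earlier columns, the law of the next is a mixture of box laws. The two copies can therefore be made to agree on it with probability at least $(h+1)^{-C}$.

For (i), work outward from the flipped spin, and couple identically beyond the first agreeing column on each side. For (ii), work inward from both sides, and couple identically between two agreeing columns. ∎

### 4.3 Proof of Theorem 1

Take $w$ large, $\ell=w^{q+1}$ and $r=\lceil A\log w\rceil$, with $A$ a large constant. Let $R$ be a rectangle of width $\ell$ and height $h\le w$. For a boundary site $i$, let $\mathsf k(R,i)$ be the expected number of disagreements in an optimal coupling when $i$ is flipped, maximized over the other boundary spins.

Lemma 2(i) gives $\mathsf k(R,i)\le(w+1)^q$. If $i$ lies above or below $R$, more than $w$ from the corners, then
$$\mathsf k(R,i)\le1+(r+1)^q.\tag{7}$$
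For $h\le r$, this is again Lemma 2(i). Otherwise, let $\tau'$ be the row of $R$ at distance $r$ from $i$. Flipping $i$ multiplies the weights by a function $f$ of its neighbors, with $c\le f\le C$. So it multiplies the law of $\tau'$ by $\mathbb E(f|\tau')/\mathbb Ef$.

By Lemma 2(ii), $\mathbb E(f|\tau')$ is within $Ce^{-w/r^q}$ of its value on a ring of circumference $\ell$. On the ring it is a ratio of two entries of $\mathcal T^r$, times a factor independent of $\tau'$. By Lemma 1, this ratio is independent of $\tau'$ up to a relative error $O(e^{-cr})$.

For large $A$, the two laws of $\tau'$ therefore differ by at most $1/(\ell w)$. Couple them optimally. When they agree, couple identically on the far side of $\tau'$ and use Lemma 2(i) on the near side. This proves (7).

Now consider all translates of the $\ell\times w$ block. Frozen rows only cut a block into independent rectangles of smaller height. A free site lies in $\ell w$ blocks. The sum of its influences $\mathsf k$ on the blocks adjacent to it is at most
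$$2\ell\big(1+(r+1)^q\big)+Cw(w+1)^q\le\ell w/4$$
for large $w$. Fix such a $w$. By continuity, the sum stays below $\ell w/2$ under sufficiently small fields.

The Dobrushin–Shlosman criterion [7] states that $\sum_{i\in\partial R}\mathsf k(R,i)<|R|$ for one finite $R$ implies uniqueness. It has just been verified.

Next, resample each block at rate $1/(\ell w)$. Path coupling contracts the Hamming distance at rate at least $1/2$, so this dynamics has gap at least $1/2$ [17]. The blocks have a fixed size, so the variance in a block is at most a constant times the sum of its single-site variances. This gives (1). ∎

## 5. Free energy and the instability

This section proves Proposition 1. As in Baxter's treatment [18], the bond correlation is expressed through its own coupling and one symmetric parameter.

Put $\sin a=\Delta/C_1$, so that $\cos a=\sqrt D/C_1$. In (6), substitute $\cos k'=(\sin a+\cos k)/(1+\sin a\cos k)$, pair $k'$ with $\pi-k'$, and put $t=\tan k'$. This gives
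$$m=\frac2\pi\int_0^\infty\frac{\sin a\cos a}{\cos^2a+t^2}\,\frac{dt}{\sqrt{(1+t^2)(1+t^2/D)}} .$$
Direct differentiation shows that
$$\frac1{\sqrt{1+t^2}}\,\partial_a\frac{\sin a\cos a}{\cos^2a+t^2}=\partial_t\frac{t\sqrt{1+t^2}}{\cos^2a+t^2}.$$
Integration by parts at fixed $D$ then yields
$$m_a=\frac2\pi\int_0^\infty\frac{t\sqrt{1+t^2}}{\cos^2a+t^2}\bigg|_{t=\sqrt D\,v}\frac{v\,dv}{(1+v^2)^{3/2}},\qquad m_{aa}\le2m_a\tan a\quad(a>0).\tag{8}$$

Near the isotropic line, regard $m$ as a function $m(K_1,D)$, and let primes denote $K_1$-derivatives at fixed $D$. By symmetry, $\partial p/\partial K_\alpha=m(K_\alpha,D)$. Along $K=\bar K\mathbf 1+t(2,-1,-1)$, the change in $D$ is $O(t^2)$, so
$$\frac{dp}{dt}=6m't+3m''t^2+O(t^3).$$
Thus $\kappa=1/g-\chi$ with $\chi=m'$, and the cubic term is proportional to $m''$.

On the isotropic line, $\sin a=\delta:=(1-e^{-4\bar K})/2$ and $\tanh2\bar K=\delta/(1-\delta)$. From $a'=2\tanh 2K_1\cot a$ one finds
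$$a'=\frac{2\cos a}{1-\delta},\qquad a''=-\frac{8\cos a}{(1-\delta)^2},\qquad D=\frac{(1-\delta)^3(1+\delta)}{1-2\delta}.$$
Three facts follow.

1. *The shear susceptibility increases.* With $s=v^2\cosh^22\bar K$,
$$\chi=\frac4\pi\int_0^\infty\frac{\sqrt{s\,(1+(1-\delta^2)s)}}{(1-\delta)(1+s)}\,\frac{v\,dv}{(1+v^2)^{3/2}}.$$
The first factor increases in both $s$ and $\delta$, because $\delta<1/2$. So $d\chi/d\bar K>0$, and $\chi$ rises from $1$ to $4\sqrt3/\pi$.

2. *The cubic term never vanishes.* By (8), $m''=m_{aa}a'^2+m_aa''\le-4\chi<0$.

3. *The bulk susceptibility $\chi_b=dm/d\bar K$ is smaller than $\chi$.* Indeed, $\chi_b=\chi+m_D\,dD/d\bar K$, and $D$ increases with $\delta$. Also $m_D<0$, since at fixed $K_1$ the integral (6) increases with $\Delta=\sqrt{C_1^2-D}$.

Stationarity of $\Phi$ on the isotropic line means $\beta=\bar K/(J+J_em)$. Hence $d\beta/d\bar K=(1-g\chi_b)/(J+J_em)$. As long as $g\chi\le1$, both $\beta$ and $g\chi$ have positive derivatives in $\bar K$. Since $g\chi$ runs from $0$ to $\infty$, it crosses $1$ transversally. The crossing is at $T^*=J_e\chi$, and there $1/g-\chi_b>0$. ∎

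Write $K=\bar K\mathbf 1+x+y\mathbf 1/\sqrt3$, and identify the shear $x\perp\mathbf 1$ with a complex number. Permutation symmetry and Proposition 1 give the analytic expansion
$$\Phi=\Phi_0(y)+\tfrac12(\kappa+O(y))|x|^2+(b+O(y))\operatorname{Re}x^3+O(|x|^4).\tag{9}$$
Here $\Phi_0'(0)=0$, $\Phi_0''\ge c$ and $b\ge c$ for $T$ near $T^*$.

## 6. Defects and strings

This section proves Theorem 2. Take $B$ so small that the concentric ball $B'$ of twice the radius lies in a compact subset of $\mathcal P$ on which (9) applies.

### 6.1 Spins

If $f$ is odd under $\sigma\to-\sigma$, then $\mathbb E(f|K)=0$. So (1) gives $\gamma\,\mathbb Ef^2\le\mathcal E(f)$ for the confined dynamics. The dynamics is reversible and preserves oddness. Taking $f=\sigma_i$ proves (a).

### 6.2 Reduction to the strain

The splitting used here, into a Gaussian field and a rapidly mixing conditional measure, follows the strategy of [19]. Given $f$, put $\tilde f=\mathbb E(f|\sigma)$ and $F(K)=\mu_K(\tilde f)$. Then $\mathbb E(f-\tilde f)^2=\mathcal E_{\rm strain}(f)$. Together with (1), this gives $\mathbb E[\operatorname{Var}(\tilde f|K);B']\le C\mathcal E(f)$.

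Moreover, $\nabla F=-\operatorname{Cov}_{\mu_K}(\tilde f,Q)$, and (1) gives $\operatorname{Var}_{\mu_K}Q_\alpha\le CN$. By the Cauchy–Schwarz inequality,
$$\mathbb E\big[(f-F)^2+N^{-1}|\nabla F|^2;\,B'\big]\le C\mathcal E(f).\tag{10}$$
The same argument applies to the confined dynamics, with $B_\kappa$ in place of $B'$.

The Brascamp–Lieb inequality [20] states that $\operatorname{Var}F\le A^{-1}\mathbb E|\nabla F|^2$ for a density $e^{-\Psi}$ on a convex set with $\operatorname{Hess}\Psi\ge A$. Applied to the law of $K$ given $\sigma$, it shows that every function of $K$ alone satisfies
$$\mathcal E(F)\le gN^{-1}\,\mathbb E|\nabla F|^2.\tag{11}$$

### 6.3 Relaxation of the strings

On $B_\kappa$, the Brascamp–Lieb inequality gives $\operatorname{Var}F\le C(N\kappa)^{-1}\mathbb E|\nabla F|^2$. With (10), this proves $t_{\rm rel}\le C/\kappa$.

For the lower bound, use the test function $K_1-K_2$. Contraction by a factor $2$ toward the center lowers $\Phi$, so $|y|\le\delta_0\kappa/2$ with probability at least $c$. Given such a $y$, the density of $x$ is within a constant factor of its maximum on a disk of radius $c(N\kappa)^{-1/2}$, by (9). Hence $\mathbb E|x|^2\ge c/(N\kappa)$. By threefold symmetry, $\operatorname{Var}(K_1-K_2)\ge c/(N\kappa)$. Now (11) gives $t_{\rm rel}\ge c/\kappa$.

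To see the role of defects, use $f=Q_1-Q_2$, which measures a difference of string densities. It does not change under strain updates. Suppose a flip touches no defect either before or after the move. The six neighbors of the flipped spin then alternate in sign, and every $Q_\alpha$ is unchanged.

By reversibility, the remaining flips occur at rate at most $12\rho$ per site. Each changes $f$ by at most $8$, so $\mathcal E(f)\le384\rho N$. On the other hand, (6) and Laplace's method give
$$\operatorname{Var}f\ge\operatorname{Var}\mathbb E(f|K)=(2+o(1))\,N\chi^2/\kappa .$$
Since $\chi>1$, this completes the proof of (b).

### 6.4 Lifetime

Let $\Lambda(B)$ be the infimum of $N^{-1}\int|\nabla F|^2e^{-N\Phi}\big/\int F^2e^{-N\Phi}$ over $F$ supported in $B$. Then
$$c/\Lambda(B)\le t_{\rm life}\le C\big(1+1/\Lambda(B')\big).\tag{12}$$
The left inequality follows from (11). For the right one, take $f$ vanishing off $B$, and multiply the function $F$ of (10) by a cutoff equal to $1$ on $B$ and supported in $B'$. The gradient of the cutoff is harmless, because (10) also bounds $\mathbb E[F^2;B'\setminus B]$. Write $r=\kappa_N$, so that $r$ is small and $Nr^3\ge1$.

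*Upper bound on $\Lambda(B)$.* Use a radial cutoff equal to $1$ up to radius $\ell/2$ and to $0$ beyond $\ell$. Compare the annulus with the inner ball by contracting it by a factor $2$.

If $\kappa\ge N^{-1/3}$, take $\ell=\delta_0\kappa$. The contraction then lowers $\Phi$ by at least $c\kappa^3$. Otherwise take $\ell=(Nr)^{-1/2}$. Then $N\Phi=N\Phi_0(y)+O(1)$, and the contraction lowers $\Phi_0$. In both cases,
$$\Lambda(B)\le C(N\ell^2)^{-1}e^{-cN\kappa_+^3}\le Cr\,e^{-cN\kappa_+^3}.$$

*Lower bound on $\Lambda(B')$.* Let $\vartheta$ be a smooth cutoff equal to $1$ on $[0,1]$ and to $0$ beyond $2$. For a large constant $R$, put
$$\hat\Phi=\Phi-\tfrac12(\kappa+r)|x|^2\,\vartheta\big(|x|/(Rr)\big).$$
Write $G_x=|\nabla_x\hat\Phi|$ and $G_y=|\partial_y\hat\Phi|$. By (9),
$$G_x\ge c|x|^2-C(r+|y|)|x|,\qquad G_y\ge c|y|-C|x|^2.$$
Since $B'$ is small, these imply
$$|x|^2\le C(G_x+G_y^2+r^2),\qquad|y|\le C(G_y+|x|^2).\tag{13}$$
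The cubic term $\operatorname{Re}x^3$ is harmonic, so
$$\nabla_x^2\hat\Phi\le-2r+Cr\,\mathbb 1_{|x|>Rr}+C(|y|+|x|^2).$$
The constants in these estimates do not depend on $R$.

Expanding $\int(\partial F-sNF\partial\hat\Phi)^2e^{-N\hat\Phi}\ge0$ gives, in each coordinate,
$$N^{-1}\int(\partial F)^2e^{-N\hat\Phi}\ge\int\big[s(1-s)N(\partial\hat\Phi)^2-s\,\partial^2\hat\Phi\big]F^2e^{-N\hat\Phi}.$$
Take $s=1/2$ in the two shear coordinates. In the coordinate $y$, take $s$ to be a small constant times $r$. The sum of the three brackets is then at least
$$c\,(NG_x^2+NrG_y^2)-C(G_x+G_y+r^2)+\tfrac34r-Cr\,\mathbb 1_{|x|>Rr}.$$

Half of the quadratic term absorbs $C(G_x+G_y)$, at a cost $C/(Nr)\le Cr^2$. Where $|x|>Rr$, the other half is at least $cR^2r$ by (13). For large $R$ and small $r$, the sum is therefore at least $r/2$ everywhere.

With $R$ now fixed, $N|\Phi-\hat\Phi|\le C(1+N\kappa_+^3)$. Hence $\Lambda(B')\ge cr\,e^{-CN\kappa_+^3}$, and (12) gives the bounds in (c).

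Finally, start from any state. After the first strain update, the surviving part of the law has density at most $e^{CN}$ with respect to $\pi(\,\cdot\,|B)$. The probability of surviving a further time $t$ is then at most $e^{CN-t/t_{\rm life}}$. Integrating the minimum of this bound and $1$ proves the last assertion. ∎

## 7. Spin exchange

This section proves Theorem 3. Write $\mu=\mu_K$ and $\mu^0=\mu(\,\cdot\,|M=0)$. Choose $r=\lceil C\log L\rceil$ so that the error in (5) is at most $N^{-2}$.

Select an even number of rows with consecutive spacings between $Ar$ and $2Ar$, where $A$ is a large constant. Assign them alternately to two families, whose spin configurations are $X$ and $Y$. Let $Z$ denote $X$, $Y$, both or neither. Put $\bar M(Z)=\mu(M|Z)$ and $\Psi(Z)=\bar M(Z)^2/N$.

Theorem 1 gives $\operatorname{Var}(M|Z)\le CN$. Let $M'$ be the sum of the spins within distance $r$ of the rows of $Z$. There are at most $3N/A$ such spins, and $|\bar M(Z)-\mu(M'|Z)|\le1$ by (5).

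*Step 1: two estimates.* There is a constant $A_1$, independent of $A$, such that for large $A$,
$$\mu(M=0|Z)\ge cN^{-1}e^{-A_1\Psi(Z)},\qquad\mu\big(e^{2A_1\Psi(Z)}\big)\le2.\tag{14}$$

For the first estimate, condition further on all spins outside a set of at least $N/5$ mutually nonadjacent free sites. By Chebyshev's inequality, the new mean $M_1$ of $M$ is within $C\sqrt N$ of $\bar M(Z)$ with probability at least $1/2$.

The remaining spins are independent and feel bounded fields. Since $|M_1|\le5N/A$, a uniform field of size at most $C|M_1|/N$ on these spins moves the mean of $M$ to zero. A sum of independent Bernoulli variables with an integer mean has that mean as its mode [21]. So $M=0$ then has probability at least $1/(N+1)$. By Jensen's inequality, removing the field costs at most a factor $e^{CM_1^2/N}$. This proves the first estimate.

For the second, apply a field $u$ to the spins in $M'$. For $|u|\le u_0$, Theorem 1 bounds the variance of $M'$ by $CN/A$. Thus $\log\mu(e^{uM'})\le Cu^2N/A$. For $|u|>u_0$ the same bound follows from $|M'|\le3N/A$. Jensen's inequality transfers this Gaussian bound to $\mu(M'|Z)$, and the second estimate follows for large $A$.

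*Step 2: alternating between the families.* Consider the chain that samples $Y$ given $X$, then $X$ given $Y$, under $\mu^0$. Its transition probabilities satisfy
$$\mu^0(Y|X)=\mu(Y|X)\frac{\mu(M=0|X,Y)}{\mu(M=0|X)},\qquad\frac12\le\frac{\mu(Y|X)}{\mu(Y)}\le2 .$$
By (14), $\mu^0(e^{2A_1\Psi(Y)}|X)\le CNe^{A_1\Psi(X)}$. Jensen's inequality gives
$$\mu^0(\Psi(Y)|X)\le\tfrac12\Psi(X)+C\log N,$$
and likewise with $X$ and $Y$ interchanged. From any start, after $C\log N$ steps, $\Psi(X)\le C\log N$ with probability at least $1/2$.

For such an $X$, one has $\mu(\Psi(X,Y)|X)\le\Psi(X)+C$. Markov's inequality and (14) then give $\mu^0(Y|X)\ge N^{-C}\mu(Y)$ on a set of $Y$ of $\mu$-measure at least $3/4$. Any two such sets overlap in measure at least $1/2$.

Two copies of the chain can therefore be coupled within $C\log N$ steps with probability at least $N^{-C}$. So the maximal correlation of $X$ and $Y$ under $\mu^0$ is at most $1-N^{-C}$. Equivalently,
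$$\operatorname{Var}_{\mu^0}f\le N^C\mu^0\big[\operatorname{Var}_{\mu^0}(f|X)+\operatorname{Var}_{\mu^0}(f|Y)\big].\tag{15}$$

*Step 3: narrow bands.* Given $X$, order the free sites cyclically, band by band and column by column. Every interval in this order has $O(\log N)$ bonds to the other free sites.

Let $\sigma,\sigma'$ agree on $X$ and have $M=0$. The partial sums of $(\sigma-\sigma')/2$ over their disagreements form a closed walk with steps $\pm1$. Two climbers can go from a minimum of this walk to a maximum, along the two sides of the cycle, while always staying at equal heights. This is the mountain-climbing lemma [22]. It holds because the starting and final pairs are the only vertices of odd degree in the graph of equal-height pairs.

Use $\sigma'$ on the arc between the climbers that contains their starting point, and $\sigma$ elsewhere. This gives a path from $\sigma$ to $\sigma'$ of at most $N^2$ exchanges, not necessarily between neighbors.

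An intermediate configuration, the complementary mixture of $\sigma$ and $\sigma'$, and the ends of the arc together determine $(\sigma,\sigma')$. The product of the weights of the two mixtures is within a factor $e^{C\log N}$ of the product for $\sigma,\sigma'$. The canonical-path inequality [17] therefore bounds each term on the right of (15) by $N^C$ times the Dirichlet form for exchanges of arbitrary pairs.

A distant exchange can be made by neighbor exchanges in the standard way. Move the plus spin along a lattice path, and pass each run of plus spins by moving the next minus spin backward through the run. Every intermediate configuration differs from the initial one at no more than four sites. The comparison thus costs only another power of $N$, which proves the gap bound.

*Step 4: the strain.* By (14), $N^{-C}\le\mu_K(M=0)\le1$. So the constraint changes the density of $K$ on $B'$ by at most a power of $N$. Repeat Sections 6.1, 6.2 and 6.4 and the upper bound of Section 6.3, using the gap just proved and $\operatorname{Var}Q_\alpha\le N^2$. Only powers of $N$ are lost. ∎

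## 8. Conclusion

For single-spin flips in a large system, $T^*$ is a mean-field spinodal. The relaxation time diverges as $(T-T^*)^{-1}$, while individual spins decorrelate in bounded time. Below $T^*$ the lifetime of the supercooled state is of order $(T^*-T)^{-1}$, independently of the size.

Defects do limit the motion of the strings, as proposed in [2]. The lower bound $1/(192\rho\kappa)$ shows that a falling defect density slows the strings beyond the effect of the growing susceptibility. This may explain the steep growth seen in [3], although that is not proved here.

The results have three limits.

* They concern a neighborhood of the supercooled state and do not describe the later approach to stripes.
* The required system size depends on the couplings and may far exceed the sizes that were simulated.
* For exchanges, the bounds lose powers of $N$. They exclude a Vogel–Fulcher law that persists down to the finite-size window $T-T^*\sim N^{-1/3}$, since such a law would give $t_{\rm rel}\ge e^{cN^{1/3}}$. A size-independent bound on the string relaxation time for that dynamics is not obtained.
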